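\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\def\bE{\mathbb E}\def\bP{\mathbb P}\def\bT{\mathbb T}\def\bZ{\mathbb Z}
\def\hE{\widehat{\mathbb E}}\def\hP{\widehat{\mathbb P}}
\def\one{\mathbf 1}\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cN{\mathcal N}\def\cZ{\mathcal Z}\def\eps{\varepsilon}
\def\be{\begin{equation}}\def\ee{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Replica Symmetry Breaking for the Ising Kac Model and for Small Finite Range Perturbations of the Edwards--Anderson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We add to the nearest neighbor Edwards--Anderson model on $\bZ^d$, $d\ge3$, an independent, translation invariant Gaussian $p$-spin interaction of range $W$. However small its variance per site, at low positive temperature and for large but fixed $p$ and $W$ the resulting Ising spin glass has long range order and a non-trivial overlap distribution, uniformly in the volume. In particular, its two point correlation matrix has operator norm proportional to the volume. Without the nearest neighbor term we obtain the Kac $p$-spin model, whose global overlap distribution is then close to the one-step prediction of mean field theory.
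\end{abstract}

\section{Introduction and Main Result}

Fix $d\geq3$, an even integer $p$, and two powers of two $W\ll L$. On the torus $\Lambda=(\bZ/L\bZ)^d$, which has $N=L^d$ sites, set $\Lambda_x=\{y:|y-x|_\infty\le W\}$. For $\sigma\in\{-1,1\}^\Lambda$, $\beta\ge0$ and $\kappa>0$, let
\be\label{eq:H}
H(\sigma)=\beta\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+\kappa\sum_{x\in\Lambda}U_x(\sigma),\qquad
U_x(\sigma)=\frac1{|\Lambda_x|^{p/2}}\sum_{y_1,\dots,y_p\in\Lambda_x}J_{x;y_1\dots y_p}\,\sigma_{y_1}\cdots\sigma_{y_p}.
\ee
The first sum runs over nearest neighbor bonds, and all couplings are independent standard Gaussians, with law $\bP$ and expectation $\bE$. We write $\mu(\sigma)=e^{H(\sigma)}/Z$ for the Gibbs measure and $\langle\cdot\rangle$ for the average over independent samples $\sigma^1,\sigma^2$ from it. The global overlap, the local overlaps and the $p$-spin overlap of two configurations are
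\[
R=\frac1N\sum_{x}\sigma^1_x\sigma^2_x,\qquad R_x=\frac1{|\Lambda_x|}\sum_{y\in\Lambda_x}\sigma^1_y\sigma^2_y,\qquad q=\frac1N\sum_xR_x^p .
\]
Thus $\bE\, U_x(\sigma^1)U_x(\sigma^2)=R_x^p$, and the second term of \eqref{eq:H} has variance $\kappa^2$ per site. For $\kappa=0$ one recovers the Edwards--Anderson (EA) model \cite{EA}.

The two point correlation matrix $\mathbf M=(\langle\sigma_x\sigma_y\rangle)_{x,y}$ is a natural detector of a spin glass transition. For the Sherrington--Kirkpatrick model, Brennecke, Schertzer, Xu and Yau \cite{BSXY} identified it, at all high temperatures, with a resolvent whose norm diverges at the critical point; see also \cite{AG}. In the ordered phase the norm is of order $N$, and mean field theory predicts in addition that $|R|$ does not concentrate. This is replica symmetry breaking \cite{MPV}. Whether it can occur for finite range interactions in finite dimension has been debated for decades \cite{FH,NS,Fr}. We show that it occurs for \eqref{eq:H}.

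Let $f(\beta)=\lim_L N^{-1}\bE\log Z$ be the free energy of the EA model, and denote by $m=m(\beta,\kappa)$ the minimizer in
\be\label{eq:Phi}
\Phi(\kappa)=\min_{0<m\le1}\Big(\frac{f(m\beta)}m+\frac{m\kappa^2}2\Big).
\ee
It is unique, because the bracket is a strictly convex function of $1/m$ and diverges as $m\to0$.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and assume $m<1$. There is $c_0=c_0(d,\beta,\kappa)>0$ with the following property. For every $\eps>0$ there are $p_0$ and $W_0$ such that for all even $p\ge p_0$, all $W\ge W_0$ and all sufficiently large $L$,
\be\label{eq:peaks}
\bE\langle 1_{\{|R|\ge1-\eps\}}\rangle\ge1-m-\eps,\qquad \bE\langle1_{\{|R|\le1-c_0\}}\rangle\ge m-\eps,
\ee
and
\be\label{eq:gap}
\bE\langle1_{\{|R|<1-\eps,\ q>\eps\}}\rangle\le\exp(-L^{d-5/2}).
\ee
If $\beta=0$, one can replace $1-c_0$ by $\eps$ in \eqref{eq:peaks}. In all cases,
\be\label{eq:M}
N^{-1}\,\bE\|\mathbf M\|_{\rm op}\ \ge\ N^{-2}\sum_{x,y}\bE\langle\sigma_x\sigma_y\rangle^2\ \ge\ 1-m-3\eps .
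\ee
\end{theorem}

\begin{cor}\label{cor:main}
\emph{(i)} For every $\kappa>0$, the hypothesis $m<1$ holds for all large $\beta$.

\noindent\emph{(ii)} If $\beta=0$ and $\kappa>\sqrt{2\log2}$, then $m=\sqrt{2\log2}/\kappa$. As $L\to\infty$ first and $p,W\to\infty$ afterwards, the law of $R$ under $\bE\langle\cdot\rangle$ tends to $m\delta_0+\frac{1-m}2(\delta_{-1}+\delta_1)$.

\noindent\emph{(iii)} If $m<1$ and $p,W$ are large, the model on $\bZ^d$ almost surely has two Gibbs measures that differ on an even local observable.
\end{cor}

\noindent\textbf{Remarks:}
\begin{itemize}
\item[1)] For $\beta=0$, \eqref{eq:H} is the Kac $p$-spin model of Franz and Toninelli \cite{FT}, with the indicator of a cube as kernel. They showed that the free energy and the overlaps \emph{on the scale of the range} approach their mean field values as $W\to\infty$. The persistence of this order on all scales, at fixed range, is the question raised in \cite{Fr}. Theorem \ref{thm:main} answers it for large even $p$. Heuristic arguments had suggested that one-step symmetry breaking is destroyed in finite dimension \cite{MD,Mo}.

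\item[2)] By Corollary \ref{cor:main}(i), perturbations of arbitrarily small variance turn the low temperature EA model on $\bZ^3$ into a model with replica symmetry breaking. Hence the single pair of pure states predicted by droplet theory \cite{FH} cannot be stable under all such finite range perturbations.

\item[3)] The theorem does not decide the unperturbed EA model, and it does not cover small $p$. The glass phase we find is produced by the $p$-spin term. The parameters $p$ and $W$ depend on $\kappa$, and the perturbation is small in variance, not in supremum norm.

\item[4)] Recent proofs of spin glass order concern power law interactions \cite{LR1,LR2} and Migdal--Kadanoff lattices \cite{Pei}. For the EA model itself, local overlaps in the limit $d\to\infty$ are studied in \cite{HD}.

\item[5)] For large $p$, the second term in \eqref{eq:H} behaves locally like Derrida's random energy model \cite{De}, which explains \eqref{eq:Phi}. In mean field, the same mechanism is used in \cite{AL} to create an additional step of symmetry breaking.
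\end{itemize}

The proof is a Peierls argument for the region where two replicas agree. Suppose that $\sigma^2$ follows $\sigma^1$ on a set $A$ and is unrelated to it on the complement $B$. Then $\sigma^2$ gains nothing from the couplings between $A$ and $B$ being adapted to $\sigma^1$, so these couplings can be resampled. It follows that, near the interface, $\sigma^1$ is a likely configuration for the Gibbs measure $\mu_A$ with free boundary conditions.

This contradicts an information bound. A Gibbs sample biases the couplings in its favor, and the total bias exactly balances the entropy that the spins lose. The interaction terms that touch $B$ outnumber the spins in $B$ by a surface layer. The excess bias has to be paid for by the spins in $A$, which makes $\sigma^1$ exponentially unlikely under $\mu_A$.

The difficulty is that the volume terms must cancel for all $B$ at once, although we cannot compute them. We write them as sums of conditional log-likelihoods and replace each summand by a local version, at a small cost in the mean. The remaining fluctuations on scale $r$ are roughly $r^{d/2}$ and compete with a surface term $r^{d-1}$. This is the Imry--Ma comparison \cite{IM}, and it is the only place where $d\ge3$ matters. The analogy between glasses and random field models is familiar in physics \cite{BCTT}, and our multiscale union bound is in the spirit of \cite{FFS,DZ}. Concentration comes from the log-concavity of the disorder given a Gibbs sample, which is used for mean field models in \cite{BM}.

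Section \ref{sec:setup} collects these Gaussian facts and reduces the results to one estimate, Proposition \ref{prop:gap}. That estimate is proved in Section \ref{sec:peierls}, using a deterministic lemma from Appendix \ref{app}.

\section{Setup and Reduction Step}\label{sec:setup}

Collect all couplings in one standard Gaussian vector $g$, so that $H(\sigma)=g\cdot\varphi(\sigma)$. Each coordinate of $\varphi$ is a constant times a product of spins. For a set $S$ of couplings, $g_S$ and $\varphi_S$ are the restrictions to $S$, and $\bE_S$ integrates $g_S$ with respect to $\bP$. The norm $|\varphi_S|$ does not depend on $\sigma$.

For $\tau\in\{-1,1\}^\Lambda$, the gauge transformation $g\mapsto g^\tau$ changes the signs of couplings so that $g^\tau\cdot\varphi(\sigma)=g\cdot\varphi(\sigma\tau)$. It preserves $\bP$. With $\one$ the all-plus configuration, define the probability measure
\[
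d\hP=2^N\mu(\one)\,d\bP ,
\]
with expectation $\hE$. Since $\mu_g(\tau)=\mu_{g^\tau}(\one)$, we have for every $F$
\be\label{eq:gauge}
\bE\big\langle F(g^{\sigma^1},\sigma^1\sigma^2)\big\rangle=\hE\big\langle F(g,\sigma)\big\rangle .
\ee
So under $\hP$ the first replica is $\one$, and from now on $R,R_x,q$ of a single configuration $\sigma$ are its overlaps with $\one$. Gauge invariant events have the same probability under $\bP$ and $\hP$.

\begin{lemma}\label{lm:gauss}
Let $S$ be any set of couplings, possibly all of them, and let $F$ be a $\lambda$-Lipschitz function of $g_S$. Under $\hP(\,\cdot\,|g_{S^c})$ the following hold.
\begin{itemize}
\item[(a)] The mean of $g_S$ is $\bar g_S=\varphi_S(\one)-\hE[\langle\varphi_S\rangle|g_{S^c}]$.
\item[(b)] The variable $F$ minus its mean has Laplace transform at most $e^{t^2\lambda^2/2}$.
\item[(c)] If $F$ is convex, then $\hE[F(g_S-\bar g_S)|g_{S^c}]\le\bE_SF(g_S)$.
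\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is Gaussian integration by parts. The function $-\log\mu(\one)=\log Z-g\cdot\varphi(\one)$ is convex in $g$, so the conditional law of $g_S$ has a log-concave density with respect to the standard Gaussian. For any such law, (b) follows from the Bakry--\'Emery criterion and Herbst's argument \cite{Le}, and (c) is Harg\'e's inequality \cite{Ha}.
\end{proof}

Set $\bar q=\bE\langle q\rangle$. By (a) and translation invariance,
\be\label{eq:theta}
\theta:=\hE\, U_x(\one)=\kappa(1-\bar q).
\ee

\begin{lemma}\label{lm:mean}
If $m<1$, then $\limsup_{L\to\infty}|\bar q-(1-m)|\to0$ as $p,W\to\infty$.
\end{lemma}
\begin{proof}
The function $F_L(\kappa)=N^{-1}\bE\log Z$ is convex, with derivative $\kappa(1-\bar q)$. Since the minimizer in \eqref{eq:Phi} is unique, it is continuous in $\kappa$ and $\Phi'(\kappa)=\kappa m$. It therefore suffices to show that $F_L(\kappa)\to\Phi(\kappa)$, in the stated order of limits, whenever $m<1$.

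The upper bound follows from $Z^m\le\sum_\sigma e^{mH(\sigma)}$ and Jensen's inequality in the $p$-spin couplings.

For the lower bound, let $k$ be a power of two and let $f_k$ be the EA free energy per site of a cube of side $k$ with free boundary. As $f_k\to f$ locally uniformly, the minimizer $m_k$ of \eqref{eq:Phi} with $f_k$ in place of $f$ lies in $(0,1)$ for large $k$. Put $e_k=f_k'(m_k\beta)$ and $s_k=f_k(m_k\beta)-m_k\beta e_k$, the energy and entropy per site at inverse temperature $m_k\beta$. Stationarity gives $s_k=m_k^2\kappa^2/2$, so the minimum equals $\beta e_k+\kappa\sqrt{2s_k}$.

Tile $\Lambda$ by cubes of side $k$ and delete the nearest neighbor bonds between them. By Jensen's inequality this lowers $F_L$. Tile $\Lambda$ also by cubes $Q$ of side $W$, and fix a small $\delta>0$. By the law of large numbers, with probability tending to one as $W\to\infty$, a cube $Q$ carries at least $e^{(s_k-\delta)W^d}$ configurations with EA energy at least $(e_k-\delta)W^d$. Among them we greedily select a set $\mathcal C_Q$ of size at least $e^{(s_k-2\delta)W^d}$ whose pairwise overlaps have modulus at most $1-\eta$, where $\eta=\eta(\delta)>0$. In the exceptional cubes, let $\mathcal C_Q$ consist of one configuration of non-negative energy.

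If two elements of $\prod_Q\mathcal C_Q$ differ in $Q$, then $|R_x|\le1-3^{-d}\eta$ for all $x\in Q$, so $R_x^p\le\delta$ for large $p$. Hence the increments of $\sum_xU_x$ on $\prod_Q\mathcal C_Q$ dominate those of $\sqrt{(1-\delta)W^d}\sum_Q\xi_Q(\sigma_Q)$, with independent standard Gaussians $\xi_Q(\cdot)$. The Sudakov--Fernique inequality gives
\[
F_L(\kappa)\ge\beta(e_k-\delta)+\kappa\sqrt{2(1-\delta)(s_k-2\delta)}-o(1)\qquad(W\to\infty).
\]
Now let $\delta\to0$ and then $k\to\infty$.
\end{proof}

Given a power of two $K\le W$, divide $\Lambda$ into \emph{cells} of side $\ell=W/K$ and volume $v=\ell^d$. The cells form a torus $\bT$ of side $n=L/\ell$, and we identify a set of cells with the union of its sites. If $x$ lies in the cell $u$, then $\Lambda_x$ meets exactly the cells at $\ell^\infty$-distance at most $K$ from $u$, and it contains those at distance at most $K-1$. For $\eta>0$, let
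\[
D(\sigma)=\{u\in\bT:\ u\text{ contains more than }\eta v\text{ minus spins}\}.
\]

\begin{prop}\label{prop:gap}
Assume $m<1$ and let $0<\eps<1/2$. There are $K$ and $\eta\le\eps$ such that for all large $p$ and $W$, and then all large $L$,
\[
\hE\,\mu\big(\eps\le|D(\sigma)|/|\bT|\le1-\eps\big)\le\tfrac12\exp(-L^{d-5/2}).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply the proposition to $\sigma$ and to $-\sigma$, which have the same law. Outside the exceptional events there are two cases. If one of $D(\pm\sigma)$ has density below $\eps$, then $|R|\ge1-4\eps$. Otherwise, all but a fraction $2\eps$ of the cells contain more than $\eta v$ spins of each sign. For $x$ in such a cell, $|R_x|\le1-2\eta(2K+1)^{-d}$, so $q\le3\eps$ for large $p$. After renaming $\eps$, this is \eqref{eq:gap}.

To find the weights of the two cases, consider a set $\cA$ of at most $e^{hN}$ configurations. Put $w=\hE\mu(\cA)$ and $q_\cA=w^{-1}\hE\langle q1_\cA\rangle$. We claim that
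\be\label{eq:ball}
w\big(1-q_\cA+wq_\cA^2-\bar q\big)\le\kappa^{-1}\big(w\sqrt{8h}+2N^{-1/2}\big).
\ee
Write $U=\sum_xU_x=\sqrt N\,g\cdot\chi$, where $\chi(\sigma)\cdot\chi(\tau)=q(\sigma\tau)\ge0$. Let $\bar\chi=\hE\langle\chi\rangle$ and $\chi_\cA=w^{-1}\hE\langle\chi1_\cA\rangle$. By Lemma \ref{lm:gauss}(a), $\hE U(\sigma)=\kappa N\chi(\sigma)\cdot(\chi(\one)-\bar\chi)$. Let $X(\sigma)$ be $U(\sigma)-U(\one)$ minus its $\hP$-mean. By Lemma \ref{lm:gauss}(b), $\max_\cA X$ has mean at most $N\sqrt{8h}$ and standard deviation at most $2\sqrt N$. Thus $\hE\langle X1_\cA\rangle\le wN\sqrt{8h}+2\sqrt N$.

On the other hand, \eqref{eq:gauge} and the exchangeability of the two replicas give $\hE\langle(U(\sigma)-U(\one))1_\cA\rangle=0$. Therefore
\[
\hE\langle X1_\cA\rangle=\kappa Nw\,(1-q_\cA+\chi_\cA\cdot\bar\chi-\bar q).
\]
Since $\chi_\cA\cdot\bar\chi\ge w|\chi_\cA|^2\ge wq_\cA^2$, this proves \eqref{eq:ball}.

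For large $N$ the set $\{|R|\ge1-c\}$ has at most $e^{h(c)N}$ elements, where $h(c)\to0$ as $c\to0$. Fix $c_0$ with $\sqrt{8h(c_0)}\le\kappa m/4$. Let $\eps$ be small, and assume $|\bar q-(1-m)|\le\eps$ as Lemma \ref{lm:mean} permits.

For $\cA=\{|R|\ge1-c_0,\ q\le\eps\}$, the bracket on the left of \eqref{eq:ball} exceeds $m/2$, so $w\to0$ as $L\to\infty$.

For $\cA=\{|R|\ge1-\eps\}$, \eqref{eq:gap} gives $wq_\cA\le\bar q\le wq_\cA+2\eps$. In particular $w\ge1-m-3\eps$, and \eqref{eq:ball} yields
\[
(1-q_\cA)(1-wq_\cA)\le\sqrt{8h(\eps)}/\kappa+3\eps .
\]
As $1-wq_\cA\ge m-\eps$, it follows that $q_\cA\to1$ and $w\to1-m$ when $\eps\to0$. Together with \eqref{eq:gap}, these two facts give \eqref{eq:peaks}, after decreasing $\eps$.

Let $\beta=0$, so that $\kappa m=\sqrt{2\log2}$. By \eqref{eq:theta} and Lemma \ref{lm:gauss}(b), both replicas satisfy $U\ge\theta'N$ with probability tending to one, where $\theta'=\kappa(m-2\eps)$. Under $\bP$, the expected number of such pairs with $|R|>\eps_0$ and $q\le\eps$ is at most
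\[
2\cdot4^N\exp\big(-N\eps_0^2/2-N\theta'^2/(1+\eps)\big).
\]
This tends to zero if $\eps$ is small compared with $\eps_0^2$, which gives the improvement for $\beta=0$.

Finally, $\mathbf M$ is positive semidefinite with trace $N$. Hence $N\|\mathbf M\|_{\rm op}\ge\sum_{x,y}\langle\sigma_x\sigma_y\rangle^2=N^2\langle R^2\rangle$, and \eqref{eq:M} follows from \eqref{eq:peaks}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) Comparing the values $\frac12$ and $1$ in \eqref{eq:Phi}, we see that $m<1$ as soon as $2f(\beta/2)-f(\beta)<\kappa^2/4$. By convexity, the finite volume version of the left side is at most the mean entropy per site of the EA model at inverse temperature $\beta/2$. At that temperature, $\frac\beta2(1-\bE\langle\sigma_x\sigma_y\rangle^2)=\bE J_{xy}\langle\sigma_x\sigma_y\rangle\le1$ for every bond. So the mean entropy of each bond variable $\sigma_x\sigma_y$ vanishes as $\beta\to\infty$, uniformly in $L$. These variables determine $\sigma$ up to a sign, which proves (i).

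(ii) This follows from $f(0)=\log2$, the theorem, and spin flip symmetry.

(iii) The event in question is translation invariant, so it has probability zero or one. Suppose that almost surely all Gibbs measures agree on even local observables. Their common values are then the limits of the torus expectations. They are translation covariant functions of $g$, and they cluster because they come from an extremal measure. Hence, in the limit $L\to\infty$, the covariance of $R_0^p$ and $R_x^p$ under $\bE\langle\cdot\rangle$ tends to zero as $|x|\to\infty$. The average of $R_x^p$ over a large box thus has small variance. By Jensen's inequality this variance dominates that of $q$. But $\bar q$ is close to $1-m$, while $q\le\eps$ with probability close to $m$, a contradiction.
\end{proof}

\section{Proof of Proposition \ref{prop:gap}}\label{sec:peierls}

In this section $C$ denotes constants that depend only on $d,\beta,\kappa,K$. The constants $c>0$ may also depend on a parameter $\delta$. No constant depends on $p$, $W$ or $L$.

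For $B\subset\bT$, let $B^r$ be the set of cells at $\ell^\infty$-distance at most $r$ from $B$. Call $B$ \emph{proper} if $\emptyset\ne B\ne\bT$. With $a=1/(4d+4)$, define
\[
V_r(B)=B^r\cap(B^c)^r,\qquad\|B\|=\sum_{r=1,2,4,\dots,n}r^{-1-a}|V_r(B)| .
\]
For a surface that is regular on all scales, $\|B\|$ is comparable to its area. Every proper set has $\|B\|\ge n^{d-1-a}$. Moreover $V_{r+k}\subset(V_r)^k$, so $|V_{r+k}|\le(2k+1)^d|V_r|$.

Call a dyadic cube of cells \emph{mixed} if it meets both $B$ and $B^c$. The mixed cubes form a rooted subtree of the $2^d$-ary tree of dyadic cubes. Hence at most $C^j$ sets $B$ have $j$ mixed cubes. A mixed cube of side $r$ lies in $V_r(B)$, so $j\le\|B\|$. Consequently, for fixed $c$ and large $W$,
\be\label{eq:sum}
\sum_{B\text{ proper}}e^{-cv\|B\|}\le\exp\big(-\tfrac c2\,v\,n^{d-5/2}\big).
\ee
We say that an event is \emph{overwhelming} if, for large $W$, its complement has $\hP$-probability at most $\exp(-cvn^{d-5/2})$. Note that $vn^{d-5/2}=\ell^{5/2}L^{d-5/2}$.

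The following lemma, proved in Appendix \ref{app}, extracts a regular interface from an arbitrary set of intermediate density.

\begin{lemma}\label{lm:geo}
For all $k\ge1$ and $\eps,\eps'>0$ there is $C_*$, independent of $n$, with the following property. If $\eps\le|D|/|\bT|\le1-\eps$, there is a proper set $B$ with
\[
\|B\|\le C_*|V_1(B)|,\qquad|(B\triangle D)\cap V_k(B)|\le\eps'|V_1(B)| .
\]
\end{lemma}

For a cell $u$, let $g_u$ consist of the couplings $J_{x;y_1\dots y_p}$ and $J_{x,x+e_i}$ with $x\in u$. The term $g_u\cdot\varphi_u$ involves only spins in $\{u\}^K$, and $|\varphi_u|^2=(d\beta^2+\kappa^2)v$. Let
\[
s=-|\bT|^{-1}\,\hE\log\mu(\one)\ge0
\]
be the mean entropy per cell. The next lemma is the main estimate. It provides a conditional density for the couplings in $B$, and a conditional law for the spins in $B$, whose logarithms attain the exact bulk rates up to a small surface error.

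\begin{lemma}\label{lm:pred}
Fix $\delta>0$. To every proper $B$ one can attach functions $\Psi_B$ and $X_B$ of $g$ such that
\be\label{eq:norm}
\bE\big[e^{\Psi_B}\,\big|\,g_u,\,u\notin B\big]=1,\qquad\hE\bigg[\frac{e^{X_B}}{\mu(\sigma_B=\one\,|\,\sigma_{B^c}=\one)}\bigg]=1,
\ee
and such that, on an overwhelming event, all proper $B$ satisfy
\[
\Psi_B\ge(v\log2-s)|B|-\delta v\|B\|,\qquad X_B\ge-s|B|-\delta v\|B\| .
\]
\end{lemma}
\begin{proof}
\textbf{Step 1: Construction.} For $t\in\bT$, shift the dyadic grid by $t$. Order the cells by a depth-first traversal $\prec$ of the shifted tree, so that each dyadic cube is an interval. The order for $t$ is the translate of the order for $0$.

For a dyadic cube $Q\neq\bT$, let $\mu^Q$ be the Gibbs measure of the spins in $Q$ with Hamiltonian $\sum g_u\cdot\varphi_u$, summed over the $u$ with $\{u\}^K\subset Q$. Let $\mu^\bT=\mu$. By gauge invariance, $\rho^Q=2^{v|Q|}\mu^Q(\one)$ has $\bP$-mean one. For dyadic cubes $b\subset Q$, put
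\[
\psi_b^Q=\log\frac{\bE[\rho^Q\,|\,g_u,\,u\preceq b]}{\bE[\rho^Q\,|\,g_u,\,u\prec b]},\qquad
\chi_b^Q=\log\mu^Q\big(\sigma_b=\one\,\big|\,\sigma_u=\one\text{ for }u\in Q,\ u\prec b\big).
\]
If $b$ has side $r$, let $b^*$ be the dyadic cube containing it whose side $r^*$ is the smallest power of two that is at least $\min(n,\lambda r^{1+a})$. The large constant $\lambda$ is chosen below. Decompose $B$ into its maximal dyadic cubes $b$, and set
\[
\Psi_{B,t}=\sum_b\psi_b^{b^*},\qquad X_{B,t}=\sum_b\chi_b^{b^*}.
\]

Each $\exp\psi_b^{b^*}$ is a $\bP$-density for the couplings in $b$, given the earlier ones. Integrating over the cubes in decreasing order gives the first identity in \eqref{eq:norm}. Likewise, $e^{X_{B,t}}=\pi(\one|\one)$ for a gauge covariant probability kernel $\pi(\sigma_B|\sigma_{B^c})$. The second expectation in \eqref{eq:norm} therefore equals
\[
2^N\,\bE\big[\mu(\sigma_{B^c}=\one)\,\pi(\one|\one)\big]=\bE\sum_\sigma\mu(\sigma_{B^c})\,\pi(\sigma_B|\sigma_{B^c})=1 .
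\]

\textbf{Step 2: Means.} The same two computations, for a single cube, show that
\[
\hE\exp(\psi_b^{b^*}-\psi_b^\bT)=\hE\exp(\chi_b^{b^*}-\chi_b^\bT)=1 .
\]
By Jensen's inequality, the losses $\hE(\psi_b^\bT-\psi_b^{b^*})$ and $\hE(\chi_b^\bT-\chi_b^{b^*})$ are non-negative. Summed over all dyadic cubes of side $r$, either loss telescopes to
\be\label{eq:loss}
\hE\Big[\log\mu(\one)-\sum_{Q\text{ of side }r^*}\log\mu^Q(\one)\Big]=\hE H_\partial(\one)-\hE\log\sum_\sigma e^{H_\partial(\sigma)}\prod_Q\mu^Q(\sigma_Q).
\ee
Here $H_\partial$ collects the omitted terms. They belong to at most $C|\bT|/r^*$ cells, and there are none if $r^*=n$. The last logarithm in \eqref{eq:loss} is gauge invariant, and its $\bP$-mean is non-negative by Jensen's inequality. By Lemma \ref{lm:gauss}(a), \eqref{eq:loss} is therefore at most $Cv|\bT|/(\lambda r^{1+a})$.

Now average over $t$. Spread the loss of each cube evenly over its cells. By translation invariance, the average loss of a given cell on scale $r$ is at most $Cv/(\lambda r^{1+a})$. The maximal cubes of $B$ with side $r$ lie in $V_{2r}(B)$. Since all losses are non-negative, the average total loss is at most $Cv\|B\|/\lambda$.

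The exact increments are additive: $\sum_b\psi_b^\bT=\sum_{u\in B}\psi_u^\bT$, and similarly for $\chi$. Again by translation invariance, the averages over $t$ of $\hE\psi_u^\bT$ and $\hE\chi_u^\bT$ are $v\log2-s$ and $-s$. Fix $\lambda$ with $C/\lambda\le\delta/2$. For each $B$ we can then choose deterministic shifts $t$ and $t'$ such that $\Psi_B=\Psi_{B,t}$ and $X_B=X_{B,t'}$ satisfy
\[
\hE\Psi_B\ge(v\log2-s)|B|-\tfrac\delta2v\|B\|,\qquad\hE X_B\ge-s|B|-\tfrac\delta2v\|B\| .
\]

\textbf{Step 3: Fluctuations.} We treat $\psi$; the argument for $\chi$ is identical. The function $\psi_b^{b^*}$ depends only on the $g_u$ with $u\in b^*$, and its gradient in $g_u$ has norm at most $4|\varphi_u|$. Let $\cF$ be a family of dyadic cubes of side $r$. At most $(r^*/r)^d$ of them share the same $b^*$, so
\[
\Big|\nabla\sum_{b\in\cF}\psi_b^{b^*}\Big|^2\le Cv\,(r^*)^d(r^*/r)^d|\cF|\le C\lambda^{2d}v\,r^{d+2ad}|\cF| .
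\]

Fix $t$ and $r$, and let $j=j_r(B)$ be the number of mixed cubes of side larger than $r$. The maximal cubes of $B$ with side $r$ are children of these cubes. For given $j$ they form one of at most $C^j$ families $\cF$, each with $|\cF|\le2^dj$. Put $j'=j+(n/r)^{d-3/2}$, and let $\delta'$ be a small multiple of $\delta$. By Lemma \ref{lm:gauss}(b), the sum over such a family deviates from its mean by more than $\delta'vr^{d-1-a}j'$ with probability at most
\[
2\exp\big(-cv\,r^{d-2-2a(d+1)}j'\big)=2\exp\big(-cv\,r^{d-5/2}j'\big).
\]
Since $d\ge3$, this beats $C^j$ on every scale once $v$ is large. Also $r^{d-5/2}(n/r)^{d-3/2}\ge n^{d-5/2}$. A union bound over $\cF,j,r,t$ shows that, on an overwhelming event, no such deviation occurs.

On that event, using $j_r(B)\le\sum_{r'>r}|V_{r'}(B)|/r'^d$, the total deviation of $\Psi_B$ is at most
\[
\delta'v\sum_rr^{d-1-a}\big(j_r(B)+(n/r)^{d-3/2}\big)\le C\delta'v\big(\|B\|+n^{d-1-a}\big)\le\tfrac\delta2v\|B\| .\qedhere
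\]
\end{proof}

For a proper set $B$, write
\[
A=B^c,\qquad\Gamma=B^K\setminus B,\qquad O=B^{2K}\setminus B .
\]
The sizes of $\Gamma$, $O$, $V_1(B)$ and $V_{2K}(B)$ agree up to factors $C$, and all are at most $C\|B\|$.

Split $H=H_A+H_B+H_S$. The part $H_A$ contains the bonds inside $A$ and the terms $U_x$ with $\Lambda_x\subset A$, and $H_B$ is defined in the same way. The set $S$ of remaining couplings consists of the bonds between $A$ and $B$ and of the couplings of the $U_x$ with $x\in V_K(B)$. The only spins of $A$ that appear in $H_S$ are those in $O$, and $|\varphi_S|^2\le Cv|\Gamma|$. Let $\mu_A=e^{H_A}/Z_A$.

For small $\zeta>0$, let $\cN$ be the set of configurations on $O$ with at most $\zeta v|\Gamma|$ minus spins. Then
\be\label{eq:N}
\log|\cN|\le\zeta\log(C/\zeta)\,v|\Gamma| .
\ee

The first half of the Peierls argument says that $\mu_A$ cannot find the sample near the boundary of $A$.

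\begin{lemma}\label{lm:list}
Fix $\delta>0$. On an overwhelming event, all proper $B$ satisfy
\[
\log\mu_A(\sigma_O\in\cN)\le\log|\cN|-\tfrac12\theta^2v|\Gamma|+\delta v\|B\| .
\]
\end{lemma}
\begin{proof}
Let $A'=A\setminus O$. Every term of $H$ that involves a spin of $A'$ belongs to $H_A$. Hence
\[
\nu=\frac{\mu_A(\sigma_O\in\cN)}{|\cN|}\;\mu\big(\sigma_{A'}=\one\,\big|\,\sigma_{\bT\setminus A'}=\one\big)
\]
depends only on the couplings of $H_A$. Its sum over all gauge transformations $\tau\in\{-1,1\}^A$ is one, so $\bE\nu=2^{-v|A|}$. Put
\[
Y=\theta\sum_{x\in\Gamma}U_x(\one)-\tfrac12\theta^2v|\Gamma| ,
\]
where the sum runs over sites. The couplings in $Y$ occur neither in $H_A$ nor among the $g_u$ with $u\in B$, and $\bE e^Y=1$. We integrate first over the $g_u$ with $u\in B$, then over the couplings in $Y$, and obtain
\[
\hE\bigg[\frac{\nu\,2^{-v|B|}e^{\Psi_B+Y}}{\mu(\one)}\bigg]=2^{v|A|}\,\bE\big[\nu\,e^{\Psi_B+Y}\big]=1 .
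\]
Apply Markov's inequality to this identity and to the second identity in \eqref{eq:norm} for $A'$, with $X_\emptyset=0$. By \eqref{eq:sum}, on an overwhelming event all proper $B$ satisfy
\be\label{eq:markov}
\log\frac{\mu_A(\sigma_O\in\cN)}{|\cN|}\le\log\mu(\one)+v|B|\log2-\Psi_B-X_{A'}-Y+2\delta v\|B\| .
\ee

The function $\log\mu(\one)$ is $C\sqrt{v|\bT|}$-Lipschitz. The function $Y$ is $\kappa\sqrt{v|\Gamma|}$-Lipschitz, with mean $\frac12\theta^2v|\Gamma|$ by \eqref{eq:theta}. By Lemma \ref{lm:gauss}(b) and \eqref{eq:sum}, we may thus also assume
\[
\log\mu(\one)\le-s|\bT|+\delta vn^{d-1-a},\qquad Y\ge\tfrac12\theta^2v|\Gamma|-\delta v\|B\| .
\]
Insert these bounds and Lemma \ref{lm:pred} into \eqref{eq:markov}. We have $\|A'\|\le C\|B\|$, because $V_r(A')\subset V_{r+2K}(B)$. The volume terms add up to
\[
-s|\bT|+s|B|+s|A'|=-s|O|\le0 ,
\]
and the errors to at most $C\delta v\|B\|$. Replacing $\delta$ by $\delta/C$ finishes the proof.
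\end{proof}

For $\gamma>0$, we describe an interface along the boundary of $B$ by the set
\[
\cE(B)=\Big\{\sigma:\ \sigma_O\in\cN,\quad\sum_{x\in V_K(B)}R_x^p\le\gamma v|\Gamma|\Big\}.
\]
The second half of the argument bounds its Gibbs weight by the quantity just estimated.

\begin{lemma}\label{lm:res}
Fix $\delta>0$. On an overwhelming event, all proper $B$ satisfy
\[
\log\mu(\cE(B))\le\log\mu_A(\sigma_O\in\cN)+\Big(\kappa^2\gamma+\frac C\ell\Big)v|\Gamma|+C\sqrt{v|\Gamma|\log|\cN|}+2\delta v\|B\| .
\]
\end{lemma}
\begin{proof}
Assume that $\cE(B)$ is not empty, and condition on $g_{S^c}$. The function $F(g_S)=\log\sum_{\sigma\in\cE(B)}e^{H(\sigma)}$ is convex and $|\varphi_S|$-Lipschitz. By Lemma \ref{lm:gauss}(a), each term $U_x$ in $H_S$ contributes at most $\kappa^2R_x^p$ to $\bar g_S\cdot\varphi_S(\sigma)$, because $p$ is even. Each of the at most $2d\ell^{d-1}|\Gamma|$ bonds in $S$ contributes at most $2\beta^2$. So $\bar g_S\cdot\varphi_S\le(\kappa^2\gamma+C/\ell)v|\Gamma|$ on $\cE(B)$, and Lemma \ref{lm:gauss}(c) gives
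\be\label{eq:harge}
\hE[F\,|\,g_{S^c}]\le\bE_SF+(\kappa^2\gamma+C/\ell)\,v|\Gamma| .
\ee

For a configuration $\omega$ on $O$, let $T(\omega)=\sum_{\sigma_B}e^{H_B(\sigma_B)+H_S(\omega,\sigma_B)}$. A gauge transformation of $g_S$ shows that $G=\bE_S\log T(\omega)$ does not depend on $\omega$. Each $\log T(\omega)$ is $|\varphi_S|$-Lipschitz in $g_S$. The usual bound on the maximum of sub-Gaussian variables yields
\[
\bE_SF\le\log Z_A+\log\mu_A(\sigma_O\in\cN)+G+|\varphi_S|\sqrt{2\log|\cN|}.
\]
On the other hand, $Z=Z_A\sum_\omega\mu_A(\sigma_O=\omega)T(\omega)$, so Jensen's inequality gives $\bE_S\log Z\ge\log Z_A+G$.

It remains to pass from means to typical values. By Lemma \ref{lm:gauss}(b), $F$ exceeds $\hE[F|g_{S^c}]$ by more than $\delta v\|B\|$ with $\hP$-probability at most $e^{-cv\|B\|}$. The event $\log Z<\bE_S\log Z-\delta v\|B\|$ obeys the same bound under $\bP$, by Gaussian concentration. It is gauge invariant, so it obeys this bound under $\hP$ too. Since $\log\mu(\cE(B))=F-\log Z$, the lemma follows from \eqref{eq:harge} and \eqref{eq:sum}.
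\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
By Lemma \ref{lm:mean} we may assume $\theta\ge\theta_0:=\kappa m/2$. Put $\gamma=\theta_0^2/(8\kappa^2)$ and fix a power of two $K\ge2d/\gamma$. By \eqref{eq:N}, we can fix $\zeta$ so small that Lemmas \ref{lm:list} and \ref{lm:res} combine to give the following. For every $\delta>0$, on an overwhelming event, all proper $B$ satisfy
\be\label{eq:peierls}
\log\mu(\cE(B))\le-\tfrac14\theta_0^2\,v|\Gamma|+3\delta v\|B\| .
\ee

Let $\eta\le\eps$ and $\eps'$ be small. Suppose that $D=D(\sigma)$ has density in $[\eps,1-\eps]$, and let $B$ be given by Lemma \ref{lm:geo} with $k=2K$. We claim that $\sigma\in\cE(B)$.

Call the cells of $(B\triangle D)\cap V_{2K}(B)$ exceptional. There are at most $C\eps'|\Gamma|$ of them. A cell of $O$ that is not exceptional has at most $\eta v$ minus spins. So $\sigma_O$ has at most $C(\eta+\eps')v|\Gamma|$ minus spins, and it lies in $\cN$ if $\eta$ and $\eps'$ are small.

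To bound $\sum_{x\in V_K(B)}R_x^p$, we use $R_x^p\le1$ for three kinds of sites.
\begin{itemize}
\item Sites whose cell is within distance $K$ of an exceptional cell. There are at most $C\eps'v|\Gamma|$ of them.
\item Sites $x$ such that $\Lambda_x$ contains fewer than $2\eta v$ sites of some cell that it meets. Such an $x$ is within distance $(2\eta)^{1/d}\ell$ of a face of its own cell, so there are at most $C\eta^{1/d}v|\Gamma|$ of them.
\item Sites in $B^K\setminus B^{K-1}$. There are at most $(d/K)v|\Gamma|\le\frac12\gamma v|\Gamma|$ of them. To see this, pass from $B^{K-1}$ to $B^K$ one coordinate direction at a time. On a cycle, the number of points at distance exactly $j\ge1$ from a given set is non-increasing in $j$. Hence each of the $d$ steps adds at most $|\Gamma|/K$ cells.
\end{itemize}
For any other site $x\in V_K(B)$, the box $\Lambda_x$ contains a whole cell of $B\cap D$, and at least $2\eta v$ sites of a cell of $A\setminus D$. It thus contains at least $\eta v$ spins of each sign, and $R_x^p\le\exp(-2p\eta(2K+1)^{-d})$. Choosing first $\eta,\eps'$ small and then $p$ large proves the claim.

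The sets $B$ produced by Lemma \ref{lm:geo} satisfy $\|B\|\le CC_*|\Gamma|$. We now take $\delta$ so small that, for these sets, the right side of \eqref{eq:peierls} is at most $-\delta v\|B\|$. Summing over them with \eqref{eq:sum}, and adding the probability that \eqref{eq:peierls} fails, we get
\[
\hE\,\mu\big(\eps\le|D(\sigma)|/|\bT|\le1-\eps\big)\le2\exp\big(-c\,\ell^{5/2}L^{d-5/2}\big).
\]
For large $W=K\ell$, this is the assertion.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lm:geo}}\label{app}

Here $C$ and $c\in(0,1)$ depend only on $d$, and neighbors are cubes that share a face. We use the discrete $\ell^1$ Poincar\'e inequality in the following form. Color the points of a box with sides $b$ or $2b$ in two colors. Then the rarer color occupies at most $Cb$ times as many points as have a neighbor of the other color in the box.

\textbf{Step 1: Coarse graining.} Let $b$ be a large power of two. Put $r_0=1$ and $r_j=b^jr_{j-1}$, except that the first value to reach or exceed $n$ is replaced by $n$, and the sequence stops there. A $j$-cube is a dyadic cube of side $r_j$. Let $D_0=D$, and let $D_j$ be the union of the $j$-cubes that are at least half filled by $D_{j-1}$. The color of a $j$-cube records whether it lies in $D_j$. Let $P_j$ be the set of $j$-cubes that have a neighbor of the other color.

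The last set $D_j$ is $\emptyset$ or $\bT$. Hence there is a scale $J$, not the last one, with $|D_J\triangle D_{J+1}|\ge\eps2^{-J-1}|\bT|$. By the Poincar\'e inequality in each $(J+1)$-cube,
\be\label{eq:top}
|\bT|\le C\eps^{-1}(2b)^{J+1}r_J^d\,|P_J| .
\ee

\textbf{Step 2: Following the interface down the scales.} We choose sets $\cZ_j\subset P_j$ for $j=J,\dots,0$, starting from $\cZ_J=P_J$. Given $\cZ_j$ with $j\ge1$, let $\cZ_j(t)$ be the union of the $j$-cubes within $\ell^\infty$-distance $t$ of $\cZ_j$, measured in $j$-cubes. Let $k_j(t)$ be the number of cubes of $P_{j-1}$ in $\cZ_j(t)$. The Poincar\'e inequality on pairs of neighbors of opposite color, and a trivial count, give
\[
k_j(1)\ge c\,b^{j(d-1)}|\cZ_j|,\qquad k_j(t)\le(2t+1)^db^{jd}|\cZ_j| .
\]

Let $\eps''>0$ be small and $\eps_j=\eps''(c/2)^j$. If $b$ is large, depending only on $d$ and $\eps''$, there is $1\le t_j\le b^j-4$ with
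\[
k_j(t_j+4)\le(1+\eps_j)\,k_j(t_j).
\]
Indeed, otherwise $(1+\eps_j)^{b^j/4-1}\le Cb^{j(d+1)}$, which is false for all $j\ge1$ when $b$ is large.

Let $\cZ_{j-1}$ consist of the cubes of $P_{j-1}$ in $\cZ_j(t_j)$, and let $\mathcal Y_{j-1}$ consist of those in $\cZ_j(t_j+4)\setminus\cZ_j(t_j)$. With $\alpha_j=r_j^{d-1}|\cZ_j|$, we have
\be\label{eq:alpha}
\alpha_j\le c^{-j}\alpha_0,\qquad|\mathcal Y_{j-1}|\le\eps_j|\cZ_{j-1}| .
\ee

Put $\Omega_j=\cZ_j(t_j+2)$ for $1\le j\le J$, and $\Omega_0=\emptyset$, $\Omega_{J+1}=\bT$. Since $b^jr_j\le r_{j+1}$ for $j<J$, we have $\cZ_j(t_j+4)\subset\cZ_{j+1}(t_{j+1}+1)$. Say that the cells of $\Omega_{j+1}\setminus\Omega_j$ have level $j$. The levels of neighboring cells differ by at most one. Define $B$ by letting it coincide with $D_j$ on the cells of level $j$.

We take $b>k+1$. Then $B=D$ within distance $k+1$ of $\cZ_0$. In particular $B$ is proper and $\alpha_0\le|V_1(B)|$.

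\textbf{Step 3: The boundary of $B$.} Call a face between $B$ and $B^c$ regular if it belongs to a cell of $\cZ_0$. The other faces are of two types.

First, both adjacent cells may have the same level $j$. Then they lie in two cubes of $\mathcal Y_j$, and $j<J$. These faces have total area at most $2d\,r_j^{d-1}|\mathcal Y_j|$.

Second, the levels may be $j$ and $j+1$. Then the face lies between neighboring $(j+1)$-cubes $Q\subset\Omega_{j+1}$ and $Q'\not\subset\Omega_{j+1}$, both outside $\cZ_{j+1}(t_{j+1}+1)$. On $Q$ the set $B$ equals $D_j$, and on $Q'$ it has the majority color of $D_j$. Consider the rows of $j$-cubes in $Q\cup Q'$ perpendicular to the common face. A row that crosses the boundary of $B$ at that face either contains a cube of $\mathcal Y_j$, or consists entirely of the minority color of $Q'$. By the Poincar\'e inequality in $Q'$, the number of rows of the latter kind is at most $C$ times the number of cubes of $\mathcal Y_j$ in $Q'$. So these faces also have total area at most $Cr_j^{d-1}|\mathcal Y_j|$.

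In both cases the faces are unions of whole faces of $j$-cubes. By \eqref{eq:alpha}, the area of all non-regular faces is at most
\be\label{eq:art}
C\sum_j\eps_{j+1}\alpha_j\le C\eps''\alpha_0 .
\ee
A cell of $(B\triangle D)\cap V_k(B)$ is within distance $k$ of a boundary face, and that face cannot be regular. For small $\eps''$, \eqref{eq:art} thus gives the second bound of the lemma.

\textbf{Step 4: The norm of $B$.} Let $r_j\le r<r_{j+1}$ with $j<J$. The cells within distance $r$ of a boundary face that touches $\Omega_{j+1}$ lie in $\cZ_{j+1}(t_{j+1}+4)$. The volume of this set is at most
\[
Cb^{(j+1)d}\,r_{j+1}\alpha_{j+1}\le Cb^{(j+1)(d+1)}c^{-j-1}\,r\alpha_0 .
\]
All other boundary faces are unions of faces of cubes of side larger than $r$. By \eqref{eq:art}, their $r$-neighborhood has volume at most $Cr\alpha_0$.

For $r\ge r_J$ we use $|V_r(B)|\le|\bT|$ together with \eqref{eq:top} and \eqref{eq:alpha}. Altogether, there is $C_1=C_1(d,b,\eps)$ such that $|V_r(B)|\le C_1^{j+1}r\alpha_0$, where $j\le J$ is the largest index with $r_j\le r$. Since $r_j=b^{j(j+1)/2}$,
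\[
\|B\|\le C\alpha_0\sum_{j\ge0}C_1^{j+1}\,b^{-aj(j+1)/2}\le C_*|V_1(B)| .\qquad\qed
\]

\end{document}
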